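# Optimal discrete Fourier uniqueness sets near the spheres of radius √n

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Schwartz function on $\mathbb R^d$, $d\ge2$, is determined by the values that it and its Fourier transform take on the spheres $|x|^2=0,1,2,\dots$. We determine how far these spheres can be thinned out and displaced. It suffices to keep a set of angular mesh $\delta/n$ on the $n$-th sphere. Each remaining point may then be moved so that $|x|^2$ changes by $\delta n^{-1/2}$ if $d$ is odd, and by $\delta n^{-1}$ if $d$ is even. All three exponents are sharp. This gives optimal forms of theorems of Viazovska and of Ramos–Stoller. The proof treats Schwartz functions as smooth vectors for $\widetilde{SL}(2,\mathbb R)$.

## 1. Introduction

A pair $(X,Y)$ of subsets of $\mathbb R^d$ is a *Fourier uniqueness pair* if the only $f\in\mathscr S(\mathbb R^d)$ with $f|_X=0$ and $\hat f|_Y=0$ is zero. Building on Radchenko–Viazovska [RV], Stoller [St] showed that one can take both sets to be the union of the spheres $|x|^2=n$, $n\ge0$. This paper asks which discrete sets lying on or near these spheres keep that property. The difficulty is that the radial spacing of the spheres is exactly critical, so there is no excess density to absorb errors.

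### 1.1 Background from representation theory

The operators $i|x|^2$ and $i\Delta$ generate a unitary representation of $\widetilde{SL}(2,\mathbb R)$ on $L^2(\mathbb R^d)$. Spherical harmonics of degree $m$ contribute the lowest weight representation of weight $\kappa=m+d/2$.

We borrow our point of view from Hikawa's study [H] of deformed Schwartz spaces. There the Schwartz space is the space of smooth vectors, smoothness is tested with the compact generator alone, and the Fourier transform is an element of the group up to a phase. In the Euclidean case these facts are classical.

Multiplication by $e^{2\pi i|x|^2}$, which does not change the values on the spheres, also comes from the group. We can therefore work with identities in the group and its enveloping algebra, which treat all degrees $m$ at once. These identities degenerate when $e^{i\pi\kappa}=1$, and that occurs only in even dimensions.

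### 1.2 Results of the paper

Let $d\ge2$ and let $\mathbb S$ be the unit sphere. We call $X\subset\mathbb R^d$ an *$(\alpha_n,\beta_n)$-net* if $0\in X$ and if, for all $n\ge1$ and $\omega\in\mathbb S$, some nonzero $x\in X$ satisfies
$$\operatorname{dist}_{\mathbb S}(x/|x|,\omega)\le\alpha_n,\qquad \big||x|^2-n\big|\le\beta_n .$$

**Problem.** How fast must $\alpha_n$ and $\beta_n$ decay for any two such nets to form a Fourier uniqueness pair?

Put $\theta=1/2$ for odd $d$ and $\theta=1$ for even $d$.

**Theorem A** (Section 4.2). *There is $\delta=\delta(d)>0$ such that any two $(\delta/n,\delta n^{-\theta})$-nets $X,Y$ form a Fourier uniqueness pair. Moreover, they contain subsets $X',Y'$, with $O(R^{2d})$ points in $\{|x|\le R\}$ for $R\geq1$, such that*
$$f=\sum_{x\in X'}f(x)\,a_x+\sum_{y\in Y'}\hat f(y)\,b_y\qquad(f\in\mathscr S(\mathbb R^d)).$$
*Here $a_x,b_y$ are continuous functions independent of $f$, and the series converge absolutely and uniformly.*

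Neither rate can be improved.

**Theorem B** (Section 5.1). *Let $\alpha_n>0$ and $\liminf n\alpha_n>\pi/8$. Then the zero set of some nonzero Fourier eigenfunction in $\mathscr S(\mathbb R^d)$ is an $(\alpha_n,0)$-net.*

**Theorem C** (Section 5.2). *Let $\delta>0$, $\beta_n>0$ and $n^\theta\beta_n\to\infty$. Then the zero set of some nonzero Fourier eigenfunction in $\mathscr S(\mathbb R^d)$ is a $(\delta/n,\beta_n)$-net. For even $d$ it can be taken to be a $(0,\beta_n)$-net.*

Two earlier results are closest to ours. Ramos–Stoller [RSt] proved uniqueness for surfaces whose distance from the $n$-th sphere is super-exponentially small in $n$. Viazovska [V] proved uniqueness when the $n$-th sphere is replaced by a spherical design of strength $Bn^A$, for sufficiently large $A$ and $B$. Theorem A replaces the first condition by a power law and gives the optimal exponent $A=1$ in the second. Section 5.3 contains further comparisons.

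### 1.3 Organization of the paper

Section 2 collects standard tools. Section 3 proves estimates for smooth vectors in terms of their values on the spheres. Section 4 deduces Theorem A. Section 5 constructs the counterexamples, using a lemma from Appendix A.

### 1.4 Notation and terminology

- $\mathcal Ff(\xi)=\hat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and $\|\cdot\|$ is the $L^2$ norm.
- $t=|x|^2$ and $x=\sqrt t\,\omega$, so that $dx=\frac12t^{d/2-1}dt\,d\omega$.
- $D_j=(2\pi i)^{-1}\partial_j$. The *degree* of an operator is its total degree in the $x_j$ and $D_j$.
- A function $f$ has *parity* $\varepsilon=\pm1$ if $f(-x)=\varepsilon f(x)$.

## 2. Preliminaries

Everything in this section is known or elementary.

### 2.1 Smooth vectors

Let
$$E=|x|^2,\qquad F=-\Delta/4\pi^2,\qquad H=E-F,\qquad K=E+F.$$
The Fourier transform exchanges $E$ and $F$. Let $\mathcal H_s$ be the completion of $\mathscr S$ in the norm $\|f\|_s=\|K^{s/2}f\|$.

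**Fact 2.1** ([Fo], [Sh, Ch. IV]; see also [H, §5.2]).

1. $\bigcap_s\mathcal H_s=\mathscr S$. For $s>d/2$, the norm $\|f\|_s$ controls $\sup|f|$.
2. For $s''<s'<s$, the inclusion $\mathcal H_s\subset\mathcal H_{s'}$ is compact, and $\|f\|_{s'}\le\eta\|f\|_s+C_\eta\|f\|_{s''}$ for every $\eta>0$.
3. An operator of degree $k$ is bounded from $\mathcal H_{s+k}$ to $\mathcal H_s$. On each $\mathcal H_s$, $\mathcal F$ is unitary, and $e^{ibE},e^{ibF}$ are bounded locally uniformly in $b\in\mathbb R$.

Completing the square gives, for $g$ of parity $\varepsilon$,
$$\mathcal F(e^{i\pi t}g)=e^{i\pi d/4}e^{-i\pi t}e^{-i\pi F}g,\qquad
\mathcal F(e^{-i\pi t}g)=\varepsilon e^{-i\pi d/4}e^{i\pi t}e^{i\pi F}g.\tag{2.1}$$

Let $\Lambda\ge0$ be the square root of $-\sum_{j<k}(x_j\partial_k-x_k\partial_j)^2$. It equals $\sqrt{m(m+d-2)}$ on harmonics of degree $m$. It commutes with $E$, $F$ and $\mathcal F$, and $\|\Lambda f\|_s\lesssim\|f\|_{s+2}$.

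### 2.2 Symbols

Let $\operatorname{Op}$ denote Weyl quantization, with $\operatorname{Op}(\xi_j)=D_j$. The symbol of $H$ is $q=|x|^2-|\xi|^2$. The top symbol of $\Lambda^2$ is $\lambda=4\pi^2(|x|^2|\xi|^2-(x\cdot\xi)^2)$.

**Fact 2.2** ([Fo, Ch. 2], [Sh, Ch. IV]).

1. (Gårding's inequality.) If $P$ is symmetric of degree $2k$ and its top symbol is positive away from the origin, then $\langle Pf,f\rangle\ge C^{-1}\|f\|_k^2-C\|f\|_{k-1}^2$.
2. Let $p_1,\dots,p_l$ be real homogeneous polynomials of total degree $k$. The symbol of $\operatorname{Op}(p_1)\cdots\operatorname{Op}(p_l)$ is a sum of terms of degrees $k-2j$, real for even $j$ and imaginary for odd $j$. The $j$-th term is a fixed multilinear expression in the derivatives of the $p_i$ of order at most $j$.

In particular, if a real linear combination of such products is symmetric, its symbol contains only the degrees $k,k-4,k-8,\dots$.

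### 2.3 Restriction to spheres

In polar coordinates,
$$\pi^2H=t(\partial_t^2+\pi^2)+\tfrac d2\partial_t-\Lambda^2/4t.\tag{2.2}$$
The coefficient of $\partial_x^\alpha$ in $\partial_t^i$ is homogeneous of degree $|\alpha|-2i\le-|\alpha|$. Hence, for integers $0\le i\le k$,
$$\int_{t\ge1/2}|x|^{2k}|\partial_t^if|^2dx\lesssim\|f\|_k^2.\tag{2.3}$$
Put $\Sigma(v)^2=\sum_{n\ge1}n^{d/2-1}\|v(\sqrt n\,\cdot)\|^2_{L^2(\mathbb S)}$. Then
$$\|v\|\lesssim\Sigma(v)+\|\nabla v\|,\qquad \Sigma(v)\lesssim\|v\|+\|\nabla v\|.\tag{2.4}$$
To see this, integrate along rays in the shells $n-1\le t\le n$ for $n\ge2$, and use the trace and Poincaré inequalities in the unit ball.

**Fact 2.3** ([St, Theorems 1 and 3]). *Let $d\ge2$ and $f\in\mathscr S(\mathbb R^d)$. If $f$ and $\hat f$ vanish on $\sqrt n\,\mathbb S$ for all integers $n\ge0$, then $f=0$.*

## 3. Estimates for smooth vectors

Let $s\ge2d+6$ be an even integer. In Sections 3 and 4, constants written $c$ or $c_1$ depend only on $d$. Other constants may also depend on $s$. For $f\in\mathscr S$ define
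$$\sigma^2=\sigma_s(f)^2=|f(0)|^2+|\hat f(0)|^2+\sum_{n\ge1}n^{s+d/2}\Big(\|f(\sqrt n\,\cdot)\|_{L^2(\mathbb S)}^2+\|\hat f(\sqrt n\,\cdot)\|_{L^2(\mathbb S)}^2\Big),$$
$$[f]^2=\big\||x|^{s-1}f\big\|^2+\big\||x|^{s-1}\hat f\big\|^2,\qquad B=\|f\|_{s-1}+\|Hf\|_{s-1}+\|\Lambda f\|_{s-1}.$$
Let $B'$ be defined like $B$, with $s-2$ in place of $s-1$. All these quantities are the same for $f$ and $\hat f$.

We write $\mathrm{neg}$ for any quantity that, for every $\eta>0$, is at most $\eta B+C_\eta(\sigma+\|f\|)$. Examples are $\sigma$, $\sqrt{B\sigma}$ and, by Fact 2.1, $B'$.

By (2.2) and (2.3),
$$\int_{t\ge1/2}|x|^{2s+2}\,|(\partial_t^2+\pi^2)f|^2dx\lesssim B^2.\tag{3.1}$$

### 3.1 The operators $H$ and $\Lambda$

**Proposition 3.1.** *We have $[Hf]+[\Lambda f]\le c_1s^2[f]+\mathrm{neg}$. Consequently $B\lesssim[f]+\sigma+\|f\|$.*

*Proof.* **Step 1: Wirtinger's inequality.** Put $g=|x|^sf$ and $u=t^{d/4}g$, and let
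$$Q(u)=\iint\big(|\partial_tu|^2-\pi^2|u|^2\big)\,dt\,d\omega .$$
Integration by parts gives
$$-2\pi^2\langle Hg,g\rangle=Q(u)+\tfrac12\big\||x|^{s-1}\Lambda f\big\|^2+\tfrac{d(d-4)}8\big\||x|^{s-1}f\big\|^2.$$
Take $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi(0)=1$, and set $w=\sum_{n\ge1}u(n,\omega)\chi(t-n)$. The norms of $w$ and $\partial_tw$ in $L^2(dt\,d\omega)$ are $O(\sigma)$.

Since $u-w$ vanishes at $t=0,1,2,\dots$, Wirtinger's inequality gives $Q(u-w)\ge0$. The cross term in $Q(u-w)$ is $2\operatorname{Re}\iint(\partial_t^2+\pi^2)u\cdot\bar w$, which is $O(B\sigma)$ by (3.1) and (2.3). Hence $Q(u)\ge-C(B\sigma+\sigma^2)$.

Add the corresponding inequality for $\hat f$. With $Z=E^{s/2}HE^{s/2}-F^{s/2}HF^{s/2}$, we obtain
$$2\pi^2\langle Zf,f\rangle+\tfrac12[\Lambda f]^2\le\tfrac12[f]^2+C(B\sigma+\sigma^2).\tag{3.2}$$

**Step 2: a lower bound for $Z$.** The top symbol of $Z$ is $q(|x|^{2s}-|\xi|^{2s})=q^2G$, where $G=\sum_{j+k=s-1}|x|^{2j}|\xi|^{2k}$. By Fact 2.2(2),
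$$Z=H\operatorname{Op}(G)H+\operatorname{Op}(e)+(\text{degree}\le2s-6).$$
Here $e$ is real and homogeneous of degree $2s-2$, and $|e|\le cs^4$ on $\{|x|=|\xi|=1\}$.

Since $G\ge|x|^{2s-2}+|\xi|^{2s-2}$, Gårding's inequality gives
$$\langle\operatorname{Op}(G)Hf,Hf\rangle\ge\tfrac12[Hf]^2-CB'^2.$$
By compactness, for large $C$ the operator
$$\operatorname{Op}(e)+cs^4(E^{s-1}+F^{s-1})+C\,HK^{s-3}H$$
has positive top symbol. Thus $\langle\operatorname{Op}(e)f,f\rangle\ge-cs^4[f]^2-CB'^2$. Inserting these bounds in (3.2) proves the first assertion.

The second follows because $B\lesssim[f]+[Hf]+[\Lambda f]+B'$, again by Gårding's inequality. ∎

### 3.2 The case $e^{i\pi\kappa}\ne1$

**Proposition 3.2.** *If $f$ has parity $\varepsilon\ne i^d$, then $\|f\|_s\lesssim B+\sigma$.*

*Proof.* Let $N_\pm=\sum_j(x_j\pm D_j)^2=e^{\mp i\pi t}Fe^{\pm i\pi t}$. Then $\mathcal FN_\pm=N_\mp\mathcal F$, and the symbols $n_\pm$ satisfy
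$$n_+n_-=q^2+\pi^{-2}\lambda,\qquad n_++n_-=4|x|^2-2q.\tag{3.3}$$
Put $k=s/2$ and $a_\pm=e^{\mp i\pi t}N_\pm^kf$. Define $\tilde a_\pm$ in the same way from $\hat f$.

We have $\|\nabla a_\pm\|^2=4\pi^2\langle N_\pm^kN_\mp N_\pm^kf,f\rangle$. By (3.3) and Fact 2.2(2), the operator here differs from $HN_\pm^{s-1}H+\pi^{-2}\Lambda^2N_\pm^{s-1}$ by one of degree at most $2s-2$. Therefore $\|\nabla a_\pm\|\lesssim B$.

On the sphere $t=n$ we have $a_++a_-=(-1)^n\big((4n)^kf+v\big)$, where
$$v=\big(N_+^k+N_-^k-(4E)^k\big)f.$$
By (3.3), the top symbol of this operator lies in the ideal generated by $q$ and $\lambda$. Hence
$$\|v\|_1\lesssim\|Hf\|_{s-1}+\|\Lambda^2f\|_{s-3}+\|f\|_{s-1}\lesssim B.$$
Now (2.4) gives $\|a_++a_-\|\lesssim B+\sigma$. The same bound holds for $\tilde a_++\tilde a_-$.

By (2.1), $\tilde a_-=e^{i\pi d/4}e^{-i\pi F}a_+$ and $\tilde a_+=\varepsilon e^{-i\pi d/4}e^{i\pi F}a_-$. Since $\|(e^{\pm i\pi F}-1)a\|\lesssim\|\nabla a\|$, it follows that
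$$\|i^da_++\varepsilon a_-\|\lesssim B+\sigma .$$
As $\varepsilon\ne i^d$, we conclude that $\|N_\pm^kf\|=\|a_\pm\|\lesssim B+\sigma$. Gårding's inequality for $N_+^s+N_-^s$ finishes the proof. ∎

### 3.3 The case $e^{i\pi\kappa}=1$

Here the two linear relations between $a_+$ and $a_-$ coincide, and we must use the next Taylor term of $e^{\pm i\pi F}$.

**Proposition 3.3.** *Let $P$ be a homogeneous harmonic polynomial of degree $m$, where $\kappa=m+d/2$ is an even integer. For Schwartz functions of the form $f=P(x)u(t)$,*
$$[f]\le c\,3^{-s}[Hf]+\mathrm{neg}.$$
*The constants in $\mathrm{neg}$ may depend on $m$, but $c$ does not.*

*Proof.* Normalize $\|P\|_{L^2(\mathbb S)}=1$. Fix a smooth $\psi$ with values in $[0,1]$, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. For $g=P(x)u_g(t)$, an odd integer $r$ and an integer $j$, put
$$M_r^jg(\tau)=\int_0^\infty\psi\,u_g\,e^{i\pi rt}\,t^{(j+\kappa)/2+i\tau}\,\frac{dt}t .$$
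By Plancherel's theorem, $\|M_r^jg\|_{L^2(\mathbb R)}=\sqrt{4\pi}\,\|\psi|x|^jg\|$. Fix $T\ge1$, and write $|\cdot|_T$ for the norm of $L^2(-T,T)$. In Steps 1 and 2, constants other than $c$ may depend on $T$ and $m$, but not on $r$.

The operator $F$ acts on $u_g$ as $-\pi^{-2}(t\partial_t^2+\kappa\partial_t)$, which is symmetric for $t^{\kappa-1}dt$. It sends $e^{i\pi rt}t^z$ to
$$e^{i\pi rt}\Big(r^2t^{z+1}-\frac{ir}\pi(2z+\kappa)t^z-\frac{z(z+\kappa-1)}{\pi^2}t^{z-1}\Big).\tag{3.4}$$

**Step 1: the sum of the frequencies $\pm1$.** Let $|r|\ge3$. By (3.4),
$$(r^2-1)|M_r^{j+2}f|_T\le|M_r^jHf|_T+C\big(|r|\,|M_r^jf|_T+|M_r^{j-2}f|_T+\|f\|_1\big).$$
The last term accounts for derivatives of $\psi$, after one more integration by parts. Taking $j=s-5$, $s-3$, $s-1$ in turn gives
$$|M_r^{s-3}f|_T\le\frac{CB'}{|r|},\qquad |M_r^{s-1}f|_T\le\frac{CB'}{r^2},\qquad |M_r^{s+1}f|_T\le\frac{|M_r^{s-1}Hf|_T+CB'}{r^2-1}.$$
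Put $l=s/2-1$. Applying (3.4) $l$ times gives
$$|M_r^1F^lHf-r^{2l}M_r^{s-1}Hf|_T\le Cr^{2l}B'.$$
By Gårding's inequality, $\||x|F^lHf\|\le2[Hf]+CB'$. Hence $|M_r^{s-1}Hf|_T\le c\,3^{-s}[Hf]+CB'$.

Poisson summation gives
$$\sum_{r\text{ odd}}M_r^jf(\tau)=\sum_{n\ge1}(-1)^nu(n)\,n^{(j+\kappa)/2-1+i\tau}.$$
For $j\le s+1$ the right side has norm $O(\sigma)$, by the mean value inequality $|\sum c_nn^{i\tau}|_T^2\lesssim\sum(T+n)|c_n|^2$ of [MV]. Write $M_\pm^j=M_1^j\pm M_{-1}^j$. Summing the bounds above over $|r|\ge3$, we get
$$|M_+^{s-1}f|_T+|M_+^{s+1}f|_T\le c\,3^{-s}[Hf]+C(B'+\sigma).\tag{3.5}$$
The same holds for $\hat f$, which is also $P$ times a radial function.

**Step 2: their difference.** Let $z=(s+1-\kappa)/2+i\tau$ with $|\tau|\le T$, and let $\Phi=\bar P\psi t^z$. Then $M_r^{s+1}g=2\int g\,\Phi\,e^{i\pi rt}dx$. Since $f$ has parity $i^d$, (2.1) gives
$$e^{-i\pi d/4}M_+^{s+1}\hat f=2\int f\,\big(e^{i\pi t}e^{i\pi F}\Phi+e^{-i\pi t}e^{-i\pi F}\Phi\big)\,dx .$$
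We have $F^2\Phi=O((1+|x|)^{s-3-d/2})$, so $F^2\Phi$ is bounded in $\mathcal H_{2-s}$. By Taylor's formula and Fact 2.1(3), so is $e^{\pm i\pi F}\Phi-\Phi\mp i\pi F\Phi$. Using (3.4) with $r=0$, we find
$$e^{-i\pi d/4}M_+^{s+1}\hat f=M_+^{s+1}f-\frac i\pi z(z+\kappa-1)M_-^{s-1}f+O(\|f\|_{s-2}).$$
Since $s$ and $\kappa$ are even, $|z(z+\kappa-1)|\ge\frac14$. Together with (3.5), this gives
$$|M_1^{s-1}f|_T+|M_{-1}^{s-1}f|_T\le c\,3^{-s}[Hf]+C(B'+\sigma).\tag{3.6}$$

**Step 3: recovering $f$.** Put $w=\psi u\,t^{(s-1+\kappa)/2}$ and $w_\pm=\frac12e^{\mp i\pi t}\big(w\pm w'/(i\pi)\big)$. Then
$$w=e^{i\pi t}w_++e^{-i\pi t}w_-,\qquad |tw_\pm'|=\frac t{2\pi}|w''+\pi^2w|.$$
By (3.1) and (2.3), $tw_\pm'$ has norm $O(B)$ in $L^2(dt/t)$. So the Mellin transform $\int w_\pm t^{i\tau}dt/t$ has $L^2$ norm at most $C_0B/T$ on $\{|\tau|>T\}$, with $C_0$ independent of $T$.

By integration by parts, this transform equals $M_{\mp1}^{s-1}f+O(1+|\tau|)M_{\mp1}^{s-3}f$. Thus (3.6) yields
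$$\big\||x|^{s-1}f\big\|\le c\,3^{-s}[Hf]+C_0B/T+C_T(B'+\sigma).$$
The same bound holds for $\hat f$, and $T$ is arbitrary. ∎

## 4. The uniqueness theorem

### 4.1 Recovery from the spheres

**Theorem 4.1.** *For all sufficiently large even $s$,*
$$\|f\|_{s+1-2\theta}+\|\Lambda f\|_{s-1}\lesssim\sigma_s(f)\qquad(f\in\mathscr S).$$

The weights in $\sigma_s$ correspond to the norm $\|f\|_{s+1}$. Thus $f$ is recovered with a loss of $2\theta$ orders, while $\Lambda f$ is recovered with no loss. These two facts account for the two rates in Theorem A.

*Proof.* Let $\mathcal N(f)$ denote the left side.

**Step 1: the estimate with an error term.** We claim that for large even $s$,
$$\mathcal N(f)\lesssim\sigma_s(f)+\|f\|.\tag{4.1}$$
If $f$ has parity different from $i^d$, Propositions 3.1 and 3.2 give $\|f\|_s+B\lesssim\|f\|_{s-1}+\sigma$. By Fact 2.1(2) we may replace $\|f\|_{s-1}$ on the right by $\|f\|$. Splitting $f$ into even and odd parts proves (4.1) for odd $d$.

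Let $d$ be even. Split $f$ into its part with harmonic degrees $m\ge2c_1s^2$ and finitely many parts $P(x)u(t)$, where $P$ runs through orthonormal bases of the remaining degrees. These projections preserve $\mathscr S$, commute with $\mathcal F$, and do not increase $\sigma$ or $\|f\|$. So we may treat each part separately.

- On the first part, $[\Lambda f]\ge2c_1s^2[f]$. Proposition 3.1 gives $[f]\le\mathrm{neg}$.
- On a part with $\kappa$ even, Propositions 3.1 and 3.3 give $[f]\le cs^23^{-s}[f]+\mathrm{neg}$. Hence $[f]\le\mathrm{neg}$ once $s$ is large in terms of $d$.
- The parts with $\kappa$ odd were treated above.

In the first two cases, the second assertion of Proposition 3.1 gives $B\lesssim\sigma+\|f\|$. This proves (4.1).

**Step 2: removing the error term.** Let $\mathcal K_s$ be the space of $L^2$ limits of sequences $f_j\in\mathscr S$ with $\sigma_s(f_j)\to0$. By (4.1), such a sequence converges in $\mathcal H_{s-1}$, and its limit satisfies $\|f\|_{s-1}\lesssim\|f\|$. By compactness, $\mathcal K_s$ is finite-dimensional.

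These spaces decrease with $s$, so they are constant for large $s$. Their elements then lie in every $\mathcal H_s$, and hence in $\mathscr S$. By uniform convergence they vanish on all the spheres, as do their Fourier transforms. Fact 2.3 gives $\mathcal K_s=0$ for large $s$.

Suppose the theorem fails for such an $s$. Take $f_j$ with $\mathcal N(f_j)=1$ and $\sigma_s(f_j)\to0$. A subsequence converges in $L^2$, necessarily to $0$. This contradicts (4.1). ∎

### 4.2 Recovery from nets

*Proof of Theorem A.* Fix $s$ as in Theorem 4.1, and let $\delta\le\frac14$. Implied constants in the estimates below do not depend on $\delta$.

For $n\ge1$ put $h=\delta/n$. Cover $\mathbb S$ by the caps $U_i$ of radius $h$ centered at a maximal $h$-separated set. There are $O(h^{1-d})$ caps, and their doubles have bounded overlap. For smooth $v$ on $\mathbb S$, the rescaled Sobolev and Poincaré inequalities give
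$$h^{d-1}\sum_i\Big(\operatorname*{osc}_{U_i}v\Big)^2\lesssim\sum_{j=1}^dh^{2j}\|\nabla^jv\|_{L^2(\mathbb S)}^2\lesssim\sum_{j=1}^dh^{2j}\|\Lambda^jv\|_{L^2(\mathbb S)}^2=:O_h(v).$$
Hence, for any $\zeta_i\in U_i$,
$$\|v\|_{L^2(\mathbb S)}^2\lesssim h^{d-1}\sum_i|v(\zeta_i)|^2+O_h(v),\qquad h^{d-1}\sum_i|v(\zeta_i)|^2\lesssim\|v\|_{L^2(\mathbb S)}^2+O_h(v).\tag{4.2}$$

Choose $x_i\in X$ with direction $\zeta_i\in U_i$ and $||x_i|^2-n|\le\delta n^{-\theta}$. Let $X'$ consist of the origin and these points, for all $n$. Each point is chosen a bounded number of times. Define $Y'$ in the same way.

With $I_n=[n-\frac12,n+\frac12]$, we have
$$|f(x_i)-f(\sqrt n\,\zeta_i)|^2\lesssim\delta^2n^{-2\theta}\int_{I_n}\big(|\partial_tf|^2+|\partial_t^2f|^2\big)(\sqrt t\,\zeta_i)\,dt .$$
Put $J_{n,j}=\sum_{k=0}^2\int_{I_n}\|\partial_t^k\Lambda^jf\|^2_{L^2(\mathbb S)}dt$. Applying both parts of (4.2) gives
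$$\|f(\sqrt n\,\cdot)\|_{L^2(\mathbb S)}^2\lesssim h^{d-1}\sum_i|f(x_i)|^2+\delta^2\sum_{j=1}^dn^{-2j}J_{n,j}+\delta^2\sum_{j=0}^dn^{-2\theta-2j}J_{n,j}.$$
Multiply by $n^{s+d/2}$ and sum over $n$. By (2.3), the last two terms contribute at most a constant times
$$\delta^2\sum_{j=1}^d\|\Lambda^jf\|^2_{s+1-2j}+\delta^2\sum_{j=0}^d\|\Lambda^jf\|^2_{s+1-2\theta-2j}\lesssim\delta^2\mathcal N(f)^2 .$$
The same argument applies to $\hat f$. For small $\delta$, Theorem 4.1 lets us absorb these terms, and we obtain
$$\|f\|_{s-1}^2\lesssim\sum_{x\in X'}(1+|x|)^{2s+2-d}|f(x)|^2+\sum_{y\in Y'}(1+|y|)^{2s+2-d}|\hat f(y)|^2 .$$

This proves uniqueness. It also shows that the map from the samples to $f$ extends to a bounded operator from the weighted $\ell^2$ space into $\mathcal H_{s-1}$, equal to zero on the orthogonal complement of the samples. Let $a_x,b_y$ be the images of the coordinate vectors. Their norms grow polynomially, while the samples of a Schwartz function decay rapidly. The interpolation formula follows by Fact 2.1(1). ∎

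A *design of strength $k$* is a finite subset of $\mathbb S$ carrying positive weights that integrate all polynomials of degree at most $k$ exactly.

**Corollary 4.2.** *There is $B_0=B_0(d)$ such that $(X,X)$ is a Fourier uniqueness pair in each of the following cases.*

1. *$X=\{0\}\cup\bigcup_{n\ge1}\sqrt n\,Z_n$, where $Z_n$ is a design of strength at least $B_0n$.*
2. *$X=\{0\}\cup\{\sqrt{n+\epsilon_n(\omega)}\,\omega:n\ge1,\ \omega\in\mathbb S\}$, where the $\epsilon_n$ are arbitrary real functions with $|\epsilon_n|\le\delta n^{-\theta}$.*

*Proof.* Part (2) is immediate. For (1) we recall why a design of strength $2l-1$ has covering radius $O(1/l)$; see [Y], [Re].

Let $p$ be the orthogonal polynomial of degree $l$ for the weight $(1-y^2)^{(d-3)/2}$. Its largest zero $y_0$ satisfies $\arccos y_0=O(1/l)$. Suppose that, for some $\omega$, we had $y=\omega\cdot\zeta<y_0$ at every node $\zeta$. The polynomial $p^2/(y-y_0)$ has mean zero and is nonpositive at the nodes, so it vanishes there. Then so does $p^2/(y-y_0)^2$, whose mean is positive. This is a contradiction. ∎

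## 5. Sharpness of the exponents

### 5.1 The angular mesh

*Proof of Theorem B.* We use the contour integrals of [RV] and [BRS]. Let $\vartheta(z)=\sum_{k\in\mathbb Z}e^{i\pi k^2z}$, and let $J=e^{-i\pi z}+24+\cdots$ be the Hauptmodul of the theta group. Both are $2$-periodic and holomorphic in the upper half-plane, and $\vartheta$ has no zeros there. They satisfy
$$\vartheta(-1/z)=(z/i)^{1/2}\vartheta(z),\qquad J(-1/z)=J(z).$$
As $\operatorname{Im}w\to\infty$, we have $\vartheta(1-1/w)\sim2(w/i)^{1/2}e^{i\pi w/4}$ and $J(1-1/w)\sim-2^{12}e^{2\pi iw}$.

Let $m\ge1$, $\kappa=m+d/2$ and $\nu=\lfloor(\kappa+2)/4\rfloor$. Since $\nu>(\kappa-2)/4$, the function $g=\vartheta^{4-2\kappa}J^\nu$ decays exponentially at the cusps $\pm1$. Hence
$$f(x)=\operatorname{Re}(x_1+ix_2)^m\cdot\frac12\int_{-1}^1g(z)e^{i\pi z|x|^2}dz,$$
integrated along the upper unit semicircle, is a Schwartz function. Hecke's identity and the substitution $z\mapsto-1/z$ give $\hat f=i^{-m}f$.

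For $|x|^2=n$, the radial factor is the coefficient of $e^{-i\pi nz}$ in $g$. It equals $1$ for $n=\nu$ and $0$ for $n>\nu$. Thus $f\ne0$, and $f$ vanishes at the origin and on all spheres with $n>\nu$.

On every sphere, each point is within angle $\pi/(2m)$ of a zero of the polynomial factor. Since $\nu/m\to\frac14$, for large $m$ we have $\pi/(2m)\le\alpha_n$ for all $n\le\nu$. ∎

**Remark 5.1.** Take a design of strength $2m-1$. Rotate each node in the $(x_1,x_2)$-plane to the $2m$ angles $\phi$ with $\cos m\phi=0$, dividing its weight equally. The result is a design of the same strength on which $\operatorname{Re}(x_1+ix_2)^m$ vanishes. So Corollary 4.2(1) is false for every $B_0<8$.

### 5.2 The radial displacement

*Proof of Theorem C.* For $\mu\in\mathbb R$ put $W=e^{-i\pi(F-\mu)/2}$ and $\zeta=e^{i\pi(d/4-\mu)}$. If $g\in\mathscr S$ is real and has parity $\zeta^2$, then (2.1) shows that
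$$f=\operatorname{Im}(e^{-i\pi t}Wg)\quad\text{satisfies}\quad\hat f=-\zeta f.\tag{5.1}$$

We use $\rho$, $\gamma$, $\varphi$ and the classes $\Sigma^k$ of Appendix A. Choose $\gamma$ to grow so slowly that $\gamma(\sqrt n)^2=o(n^\theta\beta_n)$, and that Lemma A.1(2) applies to the finitely many functions used below. Then, for any fixed $C$ and all sufficiently large $R$,
$$C(\gamma(\rho)/\rho)^{2\theta}\le\beta_n\qquad\text{whenever }n\ge1,\ |t-n|\le\tfrac12.\tag{5.2}$$
For large $n$ this holds uniformly in $R$, and for the other $n$ the left side tends to zero as $R\to\infty$.

**Step 1: even $d$.** Choose $m\in\{1,2\}$ with $4\mid d+2m$. In dimension $d+2m$, apply (5.1) with $\mu=0$ and $g=\varphi$. Taylor's formula and Lemma A.1 give $W\varphi=\varphi\,(1+O(\gamma^2\rho^{-2}))$. The resulting radial eigenfunction is
$$f_0=\varphi\,\big(-\sin\pi t+O(\gamma^2\rho^{-2})\big).$$
For large $R$ it is nonzero, and by (5.2) it vanishes on a sphere with $|t-n|\le\beta_n$ for every $n\ge1$. By Bochner's relation, $x_1\cdots x_m\,f_0(|x|)$ is the required eigenfunction on $\mathbb R^d$.

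**Step 2: an approximate solution for odd $d$.** Take $\mu=(d+2)/4$, so that $g$ must be odd. Let $y=x_1$, $p_1=\sqrt\mu$ and $p_2=\sqrt{17\mu}$. For $\nu\in\mathbb Z^2$ put
$$p_\nu=\nu_1p_1+\nu_2p_2,\qquad e_\nu=e^{2\pi ip_\nu y},\qquad w_\nu=e^{-i\pi(p_\nu^2-\mu)/2}.$$
Then $w_\nu=1$ for $\nu=(\pm1,0)$ and $(0,\pm1)$. If $\nu_1\nu_2\ne0$, then $p_\nu^2$ is irrational, so $\operatorname{Im}w_\nu\ne0$. Fix $0<a<1$ so small that
$$A_0=\sin2\pi p_1y+a\sin2\pi p_2y\quad\text{satisfies}\quad\inf(|A_0|+|A_0'|)>0.$$

Let $\mathcal T^k$ be the space of finite formal sums $\sum c_\nu e_\nu$ with $c_\nu\in\Sigma^k$. On each term $\varphi c_\nu e_\nu$, expand $W$ in powers of $F-p_\nu^2$ up to order eight. By Lemma A.1, for $G\in\mathcal T^0$ this gives
$$W(\varphi G)=\varphi\,\big(\widetilde WG+O(\rho^{-8})\big).$$
The operator $\widetilde W$ preserves each $\mathcal T^k$, and on $\mathcal T^k/\mathcal T^{k+1}$ it multiplies $c_\nu$ by $w_\nu$.

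We construct a real odd $G\in A_0+\mathcal T^1$ and a real even $V\in\mathcal T^1$ such that
$$\mathcal E:=\operatorname{Im}\widetilde WG-V\operatorname{Re}\widetilde WG\in\mathcal T^9.$$
Only indices with $\nu_1+\nu_2$ odd will occur in $G$ and $\mathcal E$, and only those with $\nu_1+\nu_2$ even in $V$.

Start with $G=A_0$ and $V=0$, so that $\mathcal E\in\mathcal T^1$. Suppose $\mathcal E\in\mathcal T^k$. Adding real $G_k,V_k\in\mathcal T^k$ changes $\mathcal E$ by $SG_k-V_kA_0$ modulo $\mathcal T^{k+1}$, where $S$ multiplies $c_\nu$ by $\operatorname{Im}w_\nu$. So $G_k$ can cancel all terms with $\nu_1\nu_2\ne0$. We check that $V_k$ can cancel the others.

Write $u=e_{(1,0)}$, $v=e_{(0,1)}$ and $L=2iA_0=u-u^{-1}+a(v-v^{-1})$. Modulo monomials with $\nu_1\nu_2\ne0$,
$$u^jvL\equiv-au^j,\qquad uv^jL\equiv-v^j\qquad(j\text{ odd},\ |j|\ge3),$$
$$uvL\equiv-v-au,\qquad uv^{-1}L\equiv au-v^{-1},\qquad u^{-1}vL\equiv v-au^{-1}.$$
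Modulo the last three expressions, $L\equiv2(1-a^2)u$. So every monomial $u^j$ or $v^j$ with $j$ odd is obtained. After solving for $G_k$ and $V_k$, take their real parts and their parts of the required parity. This completes the induction.

Modulo $\mathcal T^2$, the initial $\mathcal E$ is $\partial_{x_1}\log\varphi$ times a fixed trigonometric polynomial. We choose $V_1$ of the same form, and then $V=O(\gamma/\rho)$.

Apply (5.1) to $g=\varphi G$. With $A=\operatorname{Re}\widetilde WG\in A_0+\mathcal T^1$ and $\epsilon=\pi^{-1}\arctan V$, we obtain an odd eigenfunction $f$ satisfying
$$f/\varphi=-A\sqrt{1+V^2}\,\sin\pi(t-\epsilon)+O(\rho^{-8}).\tag{5.3}$$

**Step 3: locating the zeros.** We may assume $\delta\le1$. The first derivatives of $\epsilon$ and $A-A_0$ in $(y,t)$ are $O(\rho^{-9/10})$. So for large $R$, the surface $t-\epsilon=n$ meets each ray once, at a point with $|t-n|\lesssim\gamma/\rho$.

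Along this surface, $t$ and $A$ are functions of $y=\sqrt t\,\omega_1$, with
$$dy/d\omega_1\asymp\sqrt n,\qquad dA/dy=A_0'+O(\rho^{-9/10}).$$
Thus $|A|+|dA/dy|$ is bounded below. Over a cap of radius $\delta/n$, the variable $y$ covers an interval of length $\gtrsim\delta^2n^{-3/2}$. Hence the surface has a point over this cap where $|A|\gtrsim\delta^2\rho^{-3}$.

Move along the ray through that point, changing $t$ by $\pm\rho^{-4}$. For large $R$, the main term of (5.3) takes opposite signs at the two ends and has size $\gtrsim\delta^2\rho^{-7}$ there. So $f$ is nonzero and vanishes in between. By (5.2), this zero satisfies $|t-n|\le\beta_n$. Finally, $f(0)=0$ because $f$ is odd. ∎

### 5.3 Connection with previous work

**Remark 5.2.** Ramos–Sousa [RSo] began the study of perturbed nodes, allowing $|\epsilon_n|\le\delta n^{-5/4}$ for even functions on the line; see also [CR]. Their method, like that of [RSt], rests on bounds for modular basis functions. In Theorem A, modular forms enter only through the qualitative Fact 2.3. Gerbelli-Gauthier and Venkatesh [GV] used the Weil representation earlier, in a cohomological treatment of the unperturbed formula on the line.

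**Remark 5.3.** Applying Wirtinger's inequality to both $f$ and $\hat f$ is an idea of Kulikov–Nazarov–Sodin [KNS], who treat supercritical pairs on the line. Lysen [L] extended it to certain critical pairs. Adve [A] gave density criteria in $\mathbb R^d$ for sets that are sufficiently dense in every direction. For the spheres $|x|^2=n$, Wirtinger's inequality leaves the term $[f]$ in Proposition 3.1 uncontrolled, and Sections 3.2 and 3.3 deal with that term.

**Remark 5.4.** Radchenko–Stoller [RaS] used totally real fields to construct non-uniqueness sets with about $n^{d-1}$ points on the $n$-th sphere. Those sets thin out near the coordinate hyperplanes. They show that the mesh condition in Theorem A cannot be replaced by a count of points.

**Remark 5.5.** The choice of $V$ in Section 5.2 follows the principle behind the von Neumann–Wigner potential [NW]: a small oscillation at a resonant frequency can force a solution to decay.

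## Appendix A. Slowly decaying Schwartz weights

Fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Consider functions
$$\gamma(r)=1+\sum_{i\ge1}\chi(r/r_i),\qquad r_1\ge2^{10},\quad r_{i+1}\ge2^{10}r_i .$$
They can tend to infinity as slowly as we wish. For $r'\ge r\ge1$ and $j\ge1$ they satisfy
$$\gamma(r)\le r^{1/10},\qquad|\gamma^{(j)}(r)|\le C_jr^{-j},\qquad\gamma(r')/r'\le C\gamma(r)/r,$$
with constants independent of $(r_i)$. For $R\ge4$ put
$$\rho=(R^2+t)^{1/2},\qquad\varphi=\exp\Big(-\int_1^\rho\gamma(r)\frac{dr}r\Big).$$
Then $\varphi\in\mathscr S$, $\rho^{-\gamma(\rho)}\le\varphi\le1$ and $\partial_t\log\varphi=-\gamma(\rho)/(2\rho^2)$.

Let $\Sigma^k$ consist of the families of smooth functions $c(y,t)$, indexed by $(\gamma,R)$, such that
$$|\partial_y^i\partial_t^jc|\le C_{ij}\,\rho^{-9k/10-i-2j}\qquad(y^2\le t),$$
with $C_{ij}$ independent of $\gamma$ and $R$. We regard them as functions on $\mathbb R^d$ through $y=x_1$ and $t=|x|^2$.

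**Lemma A.1.** *Let $c\in\Sigma^k$, $p\in\mathbb R$ and $u=\varphi c\,e^{2\pi ipy}$.*

1. *We have $(F-p^2)u=\varphi\,(c'+c'')\,e^{2\pi ipy}$, where*
$$c'=\frac p{\pi i}\varphi^{-1}\partial_{x_1}(\varphi c)\in\Sigma^{k+1},\qquad c''=\varphi^{-1}F(\varphi c)\in\Sigma^{k+2}.$$
*Moreover, $F\varphi=O(\gamma^2\rho^{-2}\varphi)$.*
2. *If $\gamma$ grows slowly enough, then $|e^{ibF}u|\lesssim\varphi\rho^{-9k/10}$, uniformly in $R$ and $|b|\le\pi/2$.*

*Proof.* (1) On functions of $(y,t)$ we have $\partial_{x_1}=\partial_y+2y\partial_t$ and $\Delta=\partial_y^2+4y\partial_y\partial_t+4t\partial_t^2+2d\partial_t$. Conjugation by $\varphi$ replaces $\partial_t$ by $\partial_t-\gamma/(2\rho^2)$. The assertions follow.

(2) Write $u=\sum_{l\in\mathbb Z^d}u_l$, using a partition of unity by translates of one test function. Conjugation by $e^{ibF}$ changes $x_j$ by a bounded multiple of $D_j$. So the Sobolev inequality gives, for every $M$,
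$$|e^{ibF}u_l(x)|\le C_M(1+|x-l|)^{-M}\|u_l\|_{C^{M+d}}\le C_M'(1+|x-l|)^{-M}\varphi(l)\rho(l)^{-9k/10}.$$
The constants do not depend on $\gamma$ or $R$.

For $|x-l|\le\rho(x)^{1/2}$ we have $\rho(l)\asymp\rho(x)$, and $\varphi(l)\asymp\varphi(x)$ because $|\nabla\log\varphi|\le\rho^{-9/10}$. These terms contribute $O(\varphi\rho^{-9k/10})$.

The remaining terms contribute at most $\Psi(\rho(x))$, where $\Psi$ decreases faster than every power and is independent of $\gamma$ and $R$. It suffices to choose $\gamma$ so that $\Psi(r)\lesssim r^{-\gamma(r)-k}$. ∎
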